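\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{definition}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\newtheorem{ex}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\Qv}{Q^\vee}
\newcommand{\QB}{\mathrm{QB}}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\BQH}{\mathrm{BQH}}
\newcommand{\pair}[2]{\langle #1\,,\,#2\rangle}
\newcommand{\mcr}[1]{\lfloor #1\rfloor}
\newcommand{\sA}{\mathsf{A}}
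\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sr}{\mathsf{r}}

\begin{document}

\title[Semisimplicity of the big quantum cohomology of $G/P$]
{Semisimplicity of the big quantum cohomology of $G/P$:\\
{\small Lifting the quantum Chevalley operators}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the big quantum cohomology of every flag variety $G/P$ is
generically semisimple. More strongly, we show that this ring is regular, for
all nonzero values of the quantum parameters and all values of the
$G$-equivariant parameters. The proof is the same in all types. We lift the
quantum Chevalley operators along the affine lift of the parabolic quantum
Bruhat graph, and use the resulting translation symmetries to control the
first-order deformation of the small quantum ring.

It follows that the $F$-manifold of $G/P$ is a product of semiuniversal
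unfoldings of isolated hypersurface singularities, that $G/P$ satisfies the
Virasoro constraints, and that its big quantum $K$-ring is generically
semisimple.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to prove that the big quantum cohomology of a flag
variety $X=G/P$ is generically semisimple. Here $G$ is any complex semisimple
group and $P$ is any parabolic subgroup. We deduce this from a stronger
statement: the big quantum cohomology ring of $X$ is a regular ring.
Semisimplicity is the hypothesis under which a Frobenius manifold has canonical
coordinates and Stokes data~\cite{Du1}, and under which the Gromov--Witten
invariants of all genera are determined by those of genus zero~\cite{G3,T1}.

The problem comes from a conjecture of Dubrovin~\cite{Du2}. Its first part says
that a Fano variety has generically semisimple quantum cohomology exactly when
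its derived category has a full exceptional collection. Both properties have
long been expected for all $G/P$; see~\cite{CMPS,PS} for this folklore
conjecture. Full exceptional collections on all $G/P$ were constructed by
Samokhin and van der Kallen~\cite{SvdK}. We supply the other side.

For some flag varieties the small quantum ring is already generically
semisimple. This holds for $G/B$~\cite{Ko}, for Grassmannians~\cite{Ab}, and
for all minuscule and cominuscule varieties~\cite{CMP}. It fails for many
others~\cite{CMP,CP}, and then invariants with more than three marked points
are needed. The first such case, the symplectic Grassmannian $\mathrm{IG}(2,6)$,
was settled by Galkin, Mellit and Smirnov~\cite{GMS}. Perrin~\cite{Pe} treated
$\mathrm{IG}(2,2n)$ and $F_4/P_4$. Cruz Morales, Mellit, Perrin and
Smirnov~\cite{CMPS} showed that the big quantum ring of $\mathrm{IG}(2,2n)$ is
regular, and related it to a singularity of type $A_{n-1}$. Perrin and
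Smirnov~\cite{PS} extended this to all coadjoint varieties. These proofs go
type by type and compute particular four-point invariants. As far as we know,
they cover all the varieties of Picard rank one with a nonsemisimple small ring
for which the conjecture had been proved.

Our argument computes no four-point invariant. It rests on an idea of Lenart,
Naito, Sagaki, Schilling and Shimozono~\cite{LNSSS}, who lifted the parabolic
quantum Bruhat graph (PQBG) to the affine Weyl group and to Littelmann's poset of
level-zero weights~\cite{Li}. After the lift, quantum edges behave like ordinary
covers, and a Diamond Lemma holds for every affine simple reflection. The
equivariant quantum Chevalley operators are weighted adjacency operators of the
PQBG, so they lift as well. The Diamond Lemma then produces, for each affine
simple reflection, an operator that commutes with them. Composing these along a
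word for a translation gives a unit of the small equivariant ring which
satisfies a first-order differential equation.

To use these units, we note that the small $G$-equivariant ring is a polynomial
ring. The relations of the nonequivariant ring are the basic invariants of the
Weyl group, written in its coordinates. By the divisor axiom, the differential
equation tells us how these relations move when the product is deformed in the
direction of one of our units. This is enough to show that the Jacobian matrix
of the deformed relations has full rank.

Several ingredients have earlier sources. The route to semisimplicity through
regularity, and the passage from there to singularity theory by means of
Hertling's theorems~\cite{He}, are those of~\cite{CMPS,PS}. The affine symmetry
of equivariant quantum cohomology is due to Peterson~\cite{P}; see
also~\cite{LS}. Our translation operators and units are combinatorial versions
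of shift operators~\cite{BMO,Ir} and Seidel elements~\cite{Se}, and we claim no
novelty for their existence. Their differential equation is part of the
statement that the equivariant quantum spectrum is
Lagrangian~\cite{GK,T2,GMP}. The new step is to extract from it the rank of the
Jacobian of the big ring. We do not address the parts of Dubrovin's conjecture
that concern Stokes and connection matrices.

Section~\ref{s:notation} fixes notation. In Section~\ref{s:lift} we lift the
Chevalley operators and construct the units (see Proposition~\ref{P:unit}).
Section~\ref{s:deform} describes first-order deformations of the small ring by
rational vector fields. The main result is stated and proved in
Section~\ref{s:regular} (see Theorem~\ref{T:main}). In
Section~\ref{s:consequences} we identify the $F$-manifold of $X$ and determine
which deformation directions are needed for regularity (see
Theorem~\ref{T:F}). There we also deduce the Virasoro constraints and
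semisimplicity in quantum $K$-theory (see Corollaries~\ref{C:Vir}
and~\ref{C:QK}).

\section{Notation}
\label{s:notation}

\subsection{Root datum and invariants}
Let $G$ be a connected, simply connected, semisimple complex group, and let
$T\subset B\subset P$ be a maximal torus, a Borel subgroup and a proper
parabolic subgroup. Let $I$ be the Dynkin node set, let $J\subset I$ correspond
to $P$, and put $I'=I\setminus J$. We write $\Phi$, $W$, $\Qv$ for the root
system, Weyl group and coroot lattice, and $\Phi_J$, $W_J$, $\Qv_J$ for their
parabolic counterparts. The half-sums of $\Phi^+$ and $\Phi_J^+$ are $\rho$ and
$\rho_J$. The simple roots, simple reflections and fundamental weights are
$\alpha_i$, $r_i$ and $\omega_i$. The shortest element of $wW_J$ is $\mcr{w}$,
the set of these elements is $W^J$, and $N=|W^J|$. The weight
\[
  \lambda=\sum_{j\in I'}\omega_j
\]
is dominant and has stabilizer $W_J$.

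Let $\ft$ be the Lie algebra of $T$ and $S=\C[\ft]$. For $\mu\in\Qv$ let
$\partial_\mu$ be the derivation of $S$ with $\partial_\mu\nu=\pair{\mu}{\nu}$
for $\nu\in\ft^*$. By Chevalley's theorem, $S^W$ and $S^{W_J}$ are polynomial
rings in $|I|$ variables, and $S$ and $S^{W_J}$ are free over $S^W$. Fix
homogeneous free generators $f_i$ ($i\in I$) of $S^W$. Solomon's
theorem~\cite{So} describes the invariant polynomial $1$-forms on $\ft$:
\begin{equation}\label{E:Solomon}
  (\Omega^1_S)^W=\bigoplus_{i\in I}S^W\,df_i .
\end{equation}

\subsection{Equivariant quantum cohomology}
Let $X=G/P$. Cohomology has complex coefficients and is graded by complex
codimension. Restriction to the base point identifies $H_G^*(X)$ with $S^{W_J}$,
and we have
\[
  H_T^*(X)=H_G^*(X)\otimes_{S^W}S,\qquad H^*(X)=H_G^*(X)/(f_i\mid i\in I).
\]
Fix a homogeneous $S^W$-basis $\phi_1,\dots,\phi_N$ of $H_G^*(X)$, and let
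$\phi^1,\dots,\phi^N$ be its dual under the equivariant Poincar\'e pairing.

For $w\in W^J$ let $\sigma_w\in H_T^*(X)$ be the class of the opposite Schubert
variety of codimension $\ell(w)$. The sign of the identification
$H_T^*(\mathrm{pt})=S$ is chosen so that $\sigma_{r_j}$ restricts to
$\omega_j-w\omega_j$ at the fixed point $w$. For $j\in I'$ the class
\[
  p_j=\sigma_{r_j}-\omega_j
\]
lies in $H_G^*(X)$ and corresponds to $-\omega_j\in S^{W_J}$. For
$d\in H_2(X,\Z)=\Qv/\Qv_J$ put $q^d=\prod_{j\in I'}q_j^{\pair{d}{\omega_j}}$.
Its degree is $\int_dc_1(X)=\pair{d}{2\rho-2\rho_J}$, and each $q_j$ has
positive degree.

Let $\langle\cdots\rangle_d\in S^W$ be the equivariant Gromov--Witten invariants
of genus zero, and let $\tau=\sum_a\tau_a\phi_a$ with formal variables $\tau_a$.
The \emph{big quantum product} is
\begin{equation}\label{E:big}
  g\star_\tau h=\sum_{b}\sum_{d}\sum_{n\ge0}\frac{q^d}{n!}\,
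  \langle g,h,\phi_b,\underbrace{\tau,\dots,\tau}_{n}\rangle_d\;\phi^b .
\end{equation}
It is commutative and associative with unit $1$~\cite{FP,G1,Kim}. For degree
reasons the coefficient of each monomial in the $\tau_a$ is a polynomial in $q$.
So the following definition makes sense.

\begin{definition}
For $c\in\C^I$ and $y\in(\C^\times)^{I'}$, let $\BQH_{c,y}(X)$ be the algebra
obtained from \eqref{E:big} by setting $f_i=c_i$ and $q_j=y_j$. It is free of
rank $N$ over $\C[[\tau]]=\C[[\tau_1,\dots,\tau_N]]$.
\end{definition}

The algebra $\BQH_{0,y}(X)$ is the usual big quantum cohomology of $X$, centered
at $q=y$. Its reduction at $\tau=0$ is the small quantum ring $\QH_y(X)$.

Setting $\tau=0$ in \eqref{E:big} gives a graded ring structure on
$R^+=H_G^*(X)\otimes\C[q]$. \emph{Juxtaposition always denotes this small quantum
product.} Put
\[
  R=R^+[q_j^{-1}\mid j\in I'],\qquad R_T=R\otimes_{S^W}S .
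\]
Then $R_T$ is the small $T$-equivariant quantum ring with the $q_j$ inverted. Both
$\{\phi_a\}$ and $\{\sigma_w\}$ are bases of it over $S[q^{\pm1}]$. Let
$\vartheta_j$ be the operator $q_j\,\partial/\partial q_j$, applied to the
coefficients in either basis.

The four-point invariants define a symmetric $S^W[q^{\pm1}]$-trilinear map
$m\colon R^3\to R$ by
\[
  m(\phi,g,h)=\sum_{b,d}q^d\langle\phi,g,h,\phi_b\rangle_d\,\phi^b .
\]
For $g,h\in R$ and $j\in I'$ we have
\begin{align}
\label{E:first}
  g\star_\tau h&\equiv gh+\sum_a\tau_a\,m(\phi_a,g,h)\pmod{(\tau)^2},\\
\label{E:divisor}
  m(p_j,g,h)&=\vartheta_j(gh)-g\,\vartheta_j(h)-h\,\vartheta_j(g).
\end{align}
The second identity is the divisor axiom when $g,h\in H_G^*(X)$, and both of its
sides are $\C[q^{\pm1}]$-bilinear.

\section{Quantum Bruhat graph and the Chevalley operators}
\label{s:lift}

In this section we attach a unit of $R_T$ to each translation in the affine Weyl
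group. Only Section~\ref{ss:Chevalley} and Proposition~\ref{P:unit} are used
afterwards.

\subsection{The Chevalley formula}
\label{ss:Chevalley}
The graph $\QB(W^J)$ has vertex set $W^J$. For $w\in W^J$ and
$\gamma\in\Phi^+\setminus\Phi_J^+$ it has an edge
$w\xrightarrow{\gamma}\mcr{wr_\gamma}$ in the following two cases.
\begin{enumerate}
\item (Bruhat edge) $\ell(wr_\gamma)=\ell(w)+1$. We put $\chi=0$.
\item (Quantum edge)
$\ell(\mcr{wr_\gamma})=\ell(w)+1-\pair{\gamma^\vee}{2\rho-2\rho_J}$. We put
$\chi=1$.
\end{enumerate}
The equivariant quantum Chevalley formula of Mihalcea~\cite{Mi} (see
also~\cite{P,FW,LS}) states that, for $j\in I'$,
\begin{equation}\label{E:Chevalley}
  p_j\,\sigma_w=-(w\omega_j)\,\sigma_w+
  \sum_{w\xrightarrow{\gamma}\mcr{wr_\gamma}}
  \pair{\gamma^\vee}{\omega_j}\,q^{\chi\gamma^\vee}\sigma_{\mcr{wr_\gamma}} .
\end{equation}

Let $K$ be the fraction field of $S^W[q]$. Then $K_T=K\otimes_{S^W}S$ is the
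fraction field of $S[q]$. Put
\[
  F=R\otimes_{S^W[q^{\pm1}]}K,\qquad
  F_T=F\otimes_{S^W}S=R_T\otimes_{S[q^{\pm1}]}K_T .
\]

\begin{lem}\label{L:etale}
The algebras $F$ over $K$ and $F_T$ over $K_T$ are \'etale, and each is generated
by $p=\sum_{j\in I'}p_j$.
\end{lem}

\begin{proof}
By \eqref{E:Chevalley}, the matrix of multiplication by $p$ has entries in $S[q]$.
At $q=0$ it is triangular, with the distinct diagonal entries $-w\lambda$ for
$w\in W^J$. Hence its characteristic polynomial is separable of degree $N$.
\end{proof}

Therefore each derivation of $K_T$ extends uniquely to a derivation of $F_T$. Let
$D_j$ be the extension of $q_j\,\partial/\partial q_j$, and let $D_\mu$ be the
extension of $\partial_\mu$, where $\partial_\mu q_j=0$. The derivation $D_j$ is
$S$-linear and preserves $F$. It should not be confused with $\vartheta_j$, which
preserves $R_T$ but is not a derivation of the quantum product.

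\subsection{The lifted graph}
The group $W_\af=W\ltimes\Qv$ acts on $\ft^*\oplus\C\delta$, and hence on
$\widehat S=S[\delta]$. It fixes $\delta$, and
\begin{equation}\label{E:levelzero}
  wt_\mu\,\nu=w\nu-\pair{\mu}{\nu}\delta\qquad\text{for $\nu\in\ft^*$.}
\end{equation}
For a real affine root $\beta=\alpha+n\delta$, let $\beta^\vee$ be the functional
that agrees with $\alpha^\vee$ on $\ft^*$ and kills $\delta$. The reflection
$r_\beta=r_\alpha t_{n\alpha^\vee}$ acts by
$\nu\mapsto\nu-\pair{\beta^\vee}{\nu}\beta$. We obtain $I_\af$ from $I$ by adding
one node for each simple factor of $G$. The simple root at this node is
$\delta-\theta$, where $\theta$ is the highest root of the factor. The
reflections $r_i$ for $i\in I_\af$ generate $W_\af$.

Each element of $W_\af/(W_J\ltimes\Qv_J)$ is represented by $wt_\mu$, with
$w\in W^J$ unique and $\mu$ unique modulo $\Qv_J$. For such a coset $x$, the
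weights $x\omega_j$ ($j\in I'$) and $x\lambda$ are well defined. So is the coset
$xt_\nu$ for $\nu\in\Qv$, because translations normalize $W_J\ltimes\Qv_J$.

\begin{definition}
The lifted graph $\Gamma$ has vertex set $W_\af/(W_J\ltimes\Qv_J)$. For each
vertex $x=wt_\mu$ with $w\in W^J$, and each edge
$w\xrightarrow{\gamma}\mcr{wr_\gamma}$ of $\QB(W^J)$, it has an edge
\[
  x\xrightarrow{\ \beta\ }r_\beta x=\mcr{wr_\gamma}\,t_{\mu+\chi\gamma^\vee},
  \qquad\text{where }\beta=w\gamma+\chi\delta .
\]
\end{definition}

An edge is determined by its source and its label, and it satisfies
$\pair{\beta^\vee}{x\omega_j}=\pair{\gamma^\vee}{\omega_j}$. For $i\in I_\af$ we
call $x$ an \emph{$i$-ascent} if $\pair{\alpha_i^\vee}{x\lambda}>0$, and an
\emph{$i$-descent} if $\pair{\alpha_i^\vee}{x\lambda}<0$. The map
$x\mapsto r_ix$ exchanges these two kinds of vertices.

\begin{lem}[Diamond Lemma \cite{LNSSS}]\label{L:diamond}
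Let $i\in I_\af$.
\begin{enumerate}
\item An edge of $\Gamma$ with label $\alpha_i$ leaves $x$ if and only if $x$ is
an $i$-ascent.
\item Let $x\xrightarrow{\beta}z$ be an edge with $\beta\ne\alpha_i$. If $x$ is
an $i$-ascent, then so is $z$. If $z$ is an $i$-descent, then so is $x$. In
either case $r_ix\xrightarrow{r_i\beta}r_iz$ is an edge.
\end{enumerate}
\end{lem}

\begin{proof}
First let $G$ be simple. The level-zero weight poset on $W_\af\lambda$ is
generated by the relations $\nu<r_\beta\nu$, where $\beta$ is a positive real
root with $\pair{\beta^\vee}{\nu}>0$. By \cite[Theorem 6.5]{LNSSS}, the labels of
the edges leaving $x$ are exactly the positive real roots $\beta$ for which
$r_\beta x\lambda$ covers $x\lambda$. With this dictionary, (1) is
\cite[Lemma 6.4\,(2)]{LNSSS}, and the two cases of (2) are the two diagrams of
\cite[Lemma 6.9]{LNSSS}.

In general $\Gamma$ is the Cartesian product of the graphs of the simple factors.
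The only new case is that of (2) with $\alpha_i$ and $\beta$ in different
factors. Then $r_i\beta=\beta$ and
$\pair{\alpha_i^\vee}{x\lambda}=\pair{\alpha_i^\vee}{z\lambda}$, and the claim
follows from the product structure.
\end{proof}

\subsection{Reflection operators}
For $x=wt_\mu$ with $w\in W^J$, put $\sigma_x=q^\mu\sigma_w$. These elements form
an $\widehat S$-basis of $R_T[\delta]$, indexed by the vertices of $\Gamma$. For
$i\in I_\af$ and $j\in I'$ define $\widehat S$-linear operators by
\begin{align*}
  \sE_j\sigma_x&=\sum_{x\xrightarrow{\beta}z}\pair{\beta^\vee}{x\omega_j}\,\sigma_z,
  &\sL_j\sigma_x&=(x\omega_j)\,\sigma_x,\\
  \sA_i\sigma_x&=\begin{cases}\sigma_{r_ix}&\text{if $x$ is an $i$-descent,}\\
  0&\text{otherwise,}\end{cases}
  &\sH_{ij}\sigma_x&=\pair{\alpha_i^\vee}{x\omega_j}\,\sigma_x .
\end{align*}
By \eqref{E:Chevalley} and \eqref{E:levelzero}, the \emph{lifted Chevalley
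operator} $\nabla_j=p_j+\delta\vartheta_j$ is given by
\begin{equation}\label{E:nabla}
  \nabla_j=\sE_j-\sL_j .
\end{equation}

\begin{lem}\label{L:commutator}
We have $\sA_i\sE_j-\sE_j\sA_i=\sH_{ij}$.
\end{lem}

\begin{proof}
We apply both sides to $\sigma_x$.

\smallskip\noindent\textbf{Case 1.} Suppose that $x$ is not an $i$-descent, so
that $\sA_i\sigma_x=0$. By Lemma~\ref{L:diamond}, an edge from $x$ to an
$i$-descent must have label $\alpha_i$, and there is such an edge exactly when
$x$ is an $i$-ascent. In that event
$\sA_i\sE_j\sigma_x=\pair{\alpha_i^\vee}{x\omega_j}\sigma_x$. Otherwise
$\sA_i\sE_j\sigma_x=0$ and $\pair{\alpha_i^\vee}{x\lambda}=0$. The finite part of
$x^{-1}\alpha_i$ then lies in $\Phi_J$, so $\sH_{ij}\sigma_x=0$ too.

\smallskip\noindent\textbf{Case 2.} Suppose that $x$ is an $i$-descent. By
Lemma~\ref{L:diamond}, applying $r_i$ gives a bijection from the edges that go
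from $x$ to an $i$-descent onto the edges that leave $r_ix$ with a label other
than $\alpha_i$. Corresponding edges have the same coefficient in $\sE_j$, so
their contributions to $\sA_i\sE_j\sigma_x$ and $\sE_j\sA_i\sigma_x$ agree. The
remaining edge $r_ix\xrightarrow{\alpha_i}x$ gives
\[
  (\sA_i\sE_j-\sE_j\sA_i)\sigma_x
  =-\pair{\alpha_i^\vee}{r_ix\omega_j}\sigma_x=\sH_{ij}\sigma_x.\qedhere
\]
\end{proof}

For $v\in W_\af$ let $\bar v$ act on the coefficients only, so that
$\bar v(\sum g_x\sigma_x)=\sum v(g_x)\sigma_x$ for $g_x\in\widehat S$.

\begin{prop}\label{P:reflection}
For $i\in I_\af$, the operator $\sr_i=(1-\alpha_i\sA_i)\,\bar r_i$ is an
involution of $R_T[\delta]$. It commutes with multiplication by each $q_j$ and
with each $\nabla_j$.
\end{prop}

\begin{proof}
The matrices of $\sA_i$ and $\sE_j$ have integer entries, so these operators
commute with $\bar r_i$. Since $\sA_i^2=0$, we get
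$\sr_i^2=(1-\alpha_i\sA_i)(1+\alpha_i\sA_i)=1$. We have
$q^\nu\sigma_x=\sigma_{xt_\nu}$. The map $x\mapsto xt_\nu$ preserves $i$-descents
and commutes with $x\mapsto r_ix$. Hence $\sr_i$ commutes with $q^\nu$.

From $r_ix\omega_j=x\omega_j-\pair{\alpha_i^\vee}{x\omega_j}\alpha_i$ we obtain
\[
  \bar r_i\,\sL_j=(\sL_j-\alpha_i\sH_{ij})\,\bar r_i,\qquad
  \sA_i(\sL_j-\alpha_i\sH_{ij})=\sL_j\sA_i .
\]
Together with \eqref{E:nabla} and Lemma~\ref{L:commutator}, this gives
\begin{align*}
  \sr_i\nabla_j
  &=(1-\alpha_i\sA_i)(\sE_j-\sL_j+\alpha_i\sH_{ij})\,\bar r_i\\
  &=\bigl(\sE_j-\sL_j+\alpha_i(\sH_{ij}-\sA_i\sE_j)+\alpha_i\sL_j\sA_i\bigr)\bar r_i\\
  &=(\sE_j-\sL_j)(1-\alpha_i\sA_i)\,\bar r_i=\nabla_j\sr_i .\qedhere
\end{align*}
\end{proof}

\subsection{Units induced by translations}

\begin{prop}\label{P:unit}
For every $\mu\in\Qv$ there is a unit $s_\mu$ of $R_T$ such that
\begin{equation}\label{E:unit}
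  D_j(s_\mu)+s_\mu D_\mu(p_j)=0\qquad\text{in $F_T$, for all $j\in I'$.}
\end{equation}
\end{prop}

\begin{proof}
Choose a word $t_\mu=r_{i_1}\cdots r_{i_n}$. By Proposition~\ref{P:reflection},
the operator $\sr_{i_1}\cdots\sr_{i_n}$ is bijective and $\C[q^{\pm1}]$-linear,
and it commutes with the $\nabla_j$. It is semilinear over $\widehat S$ with
respect to $t_\mu$. So it equals $\Theta\circ\bar t_\mu$, where
$\Theta\in\mathrm{GL}_N(\widehat S[q^{\pm1}])$ is a matrix in the basis
$\{\sigma_w\}$. Let $P_j$ be the matrix of multiplication by $p_j$. Commutation
with $\nabla_j$ reads
\[
  \Theta\,t_\mu(P_j)=P_j\Theta+\delta\,\vartheta_j(\Theta).
\]
Write $\Theta=\Theta_0+\delta\Theta_1+\cdots$. By \eqref{E:levelzero} we have
$t_\mu(P_j)=P_j-\delta\,\partial_\mu(P_j)+\cdots$. The coefficients of $\delta^0$
and $\delta^1$ give
\begin{equation}\label{E:orders}
  [\Theta_0,P_j]=0,\qquad
  \vartheta_j(\Theta_0)+\Theta_0\,\partial_\mu(P_j)=[\Theta_1,P_j].
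\end{equation}
By the first equation and Lemma~\ref{L:etale}, $\Theta_0$ is $F_T$-linear. Thus it
is multiplication by $s_\mu:=\Theta_0(1)\in R_T$. This element is a unit, because
$\Theta_0$ is bijective on $R_T$.

Let $\pi_1,\dots,\pi_N$ be the $K_T$-algebra homomorphisms from $F_T$ to an
algebraic closure $\overline K_T$. A derivation $\partial$ of $K_T$ extends
uniquely to $F_T$ and to $\overline K_T$. The $\pi_k$ intertwine these extensions,
since an \'etale algebra has no nonzero $K_T$-linear derivation. There is a matrix
$U\in\mathrm{GL}_N(\overline K_T)$ such that, for every $g\in F_T$, multiplication
by $g$ has matrix $U\Delta_gU^{-1}$ with
$\Delta_g=\mathrm{diag}(\pi_1(g),\dots,\pi_N(g))$. We have
\[
  U^{-1}\,\partial(U\Delta_gU^{-1})\,U
  =\partial(\Delta_g)+[\,U^{-1}\partial(U),\Delta_g\,].
\]
A commutator with a diagonal matrix has zero diagonal. So if we conjugate the
second equation of \eqref{E:orders} by $U$ and take its $k$-th diagonal entry, we
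get $\pi_k\bigl(D_j(s_\mu)+s_\mu D_\mu(p_j)\bigr)=0$. This holds for all $k$,
which proves \eqref{E:unit}.
\end{proof}

\begin{ex}
Let $X=\PP^1$, with $\omega=\omega_1$ and $\alpha=2\omega$. Then $\Gamma$ is an
infinite chain, and $R_T=\C[\omega,p,q^{\pm1}]/(p^2-\omega^2-q)$. We have
$t_{\alpha^\vee}=r_0r_1$ and
$\sr_0\sr_1(1)=1-(\delta-\alpha)q^{-1}\sigma_{r_1}$. Hence
\[
  s_{\alpha^\vee}=1+\frac{2\omega(p+\omega)}{q}=\frac{p+\omega}{p-\omega}.
\]
Here $D_1(p)=q/(2p)$ and $D_{\alpha^\vee}(p)=\omega/p$. One finds
$D_1(s_{\alpha^\vee})/s_{\alpha^\vee}=-\omega/p$, as \eqref{E:unit} predicts.
\end{ex}

\section{First-order deformations of the small ring}
\label{s:deform}

\subsection{Polynomial coordinates}
Fix homogeneous free generators $x_k$ ($k\in I$) of the polynomial ring
$H_G^*(X)=S^{W_J}$, and regard them as elements of $R^+$.

\begin{lem}\label{L:polynomial}
The ring $R^+$ is a polynomial ring in the $x_k$ and the $q_j$.
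\end{lem}

\begin{proof}
The graded homomorphism $\C[q,x]\to R^+$ is onto modulo the $q_j$, which have
positive degree. Hence it is onto. Its source and target have the same Hilbert
series, so it is bijective.
\end{proof}

Thus $R=\C[q^{\pm1}][x]$, and $F$ is its fraction field. In particular $f_i$ and
$p_j$ are polynomials in $x$ and $q$. This is the sense in which we write
$\partial f_i/\partial x_k$ and $\partial p_j/\partial x_k$.

The elements $f_i$ and $p_j$ need not generate $R$ over $\C[q^{\pm1}]$. The next
lemma says that they nevertheless detect the poles of a vector field.

\begin{lem}\label{L:poles}
Let $\xi\colon R\to F_T$ be a $\C[q^{\pm1}]$-linear derivation. If $\xi(f_i)$ and
$\xi(p_j)$ lie in $R_T$ for all $i\in I$ and $j\in I'$, then $\xi(R)\subset R_T$.
\end{lem}

\begin{proof}
An $S^W$-basis of $S$ is both an $R$-basis of $R_T$ and an $F$-basis of $F_T$.
Taking components in it, we may assume that $\xi$ has values in $F$ and that
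$\xi(f_i),\xi(p_j)\in R$.

Consider the Jacobian matrix of the $|I|+|I'|$ polynomials $f_i,p_j$ with respect
to the $|I|$ variables $x_k$. By the chain rule and Cramer's rule, each maximal
minor multiplies each $\xi(x_k)$ into $R$. Since $R^+$ is factorial, it suffices
to show that these minors have no common irreducible factor in $R^+$.

Suppose that they have one. The minors are homogeneous, so the factor may be taken
homogeneous of positive degree. At $q=0$ it is either zero or nonconstant. Hence
the map
\[
  \psi=(f_i,-\omega_j)_{i\in I,\,j\in I'}\colon\ \ft/W_J\longrightarrow\C^I\times\C^{I'}
\]
fails to be immersive along some hypersurface. The preimage of this hypersurface
in $\ft$ has codimension one. So it contains a point $h$ that lies on at most one
root hyperplane.

If the stabilizer of $h$ in $W$ is contained in $W_J$, then $\ft/W_J\to\ft/W$ is
\'etale at the image of $h$, and $\psi$ is immersive there. Otherwise the
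stabilizer is $\{1,r_\alpha\}$ with $\alpha\notin\Phi_J$. Then $\ft\to\ft/W_J$ is
\'etale at $h$. Also $\ft/\{1,r_\alpha\}\to\ft/W$ is \'etale at the image of $h$,
so the common kernel of the $df_i$ at $h$ is $\C\alpha^\vee$. Since
$\alpha\notin\Phi_J$, we have $\pair{\alpha^\vee}{\omega_j}\ne0$ for some
$j\in I'$. Thus $\psi$ is again immersive at the image of $h$, a contradiction.
\end{proof}

\subsection{Vector fields attached to deformations}
Let $\cO_1=\C[\tau]/(\tau)^2$. Let $R_1$ be the space $R\otimes\cO_1$ with the
product \eqref{E:first}. By Lemma~\ref{L:polynomial} there is a unique
homomorphism of $\cO_1[q^{\pm1}]$-algebras
\begin{equation}\label{E:Psi}
  \Psi\colon R\otimes\cO_1=\cO_1[q^{\pm1}][x]\longrightarrow R_1,\qquad
  \Psi(x_k)=x_k ,
\end{equation}
where the source has the undeformed product. It is the identity modulo $(\tau)$,
so it is an isomorphism. Write
\[
  \Psi(g)=g+\sum_a\tau_a\,\kappa_a(g)\qquad\text{for $g\in R$.}
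\]
The maps $\kappa_a\colon R\to R$ are $\C[q^{\pm1}]$-linear, and they satisfy
\begin{equation}\label{E:kappa}
  \kappa_a(gh)=g\,\kappa_a(h)+h\,\kappa_a(g)+m(\phi_a,g,h).
\end{equation}

\begin{lem}\label{L:xi}
For each $a$ there is a $\C[q^{\pm1}]$-linear derivation $\xi_a\colon R\to F$ such
that, for all $i\in I$ and $j\in I'$,
\[
  \xi_a(f_i)=\kappa_a(f_i),\qquad \xi_a(p_j)=\kappa_a(p_j)+D_j(\phi_a).
\]
\end{lem}

\begin{proof}
Extend $m$ to $F$ by $K$-trilinearity, and let $\phi\in F$. The product
$gh+\varepsilon\,m(\phi,g,h)$, where $\varepsilon^2=0$, makes
$F\oplus\varepsilon F$ a commutative $K$-algebra with unit $1$. Indeed, the
conditions for this are linear in $\phi$, and they hold for each $\phi_a$ by
\eqref{E:first}. Since $F$ is \'etale over $K$, the projection of this algebra
onto $F$ has a unique $K$-algebra section $g\mapsto g-\varepsilon\,\eta_\phi(g)$.
In other words, there is a unique $K$-linear map $\eta_\phi\colon F\to F$ with
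\begin{equation}\label{E:eta}
  \eta_\phi(gh)=g\,\eta_\phi(h)+h\,\eta_\phi(g)-m(\phi,g,h).
\end{equation}
It vanishes on $K$. We need two further properties.

First, $D_j-\vartheta_j$ is $K$-linear. By \eqref{E:divisor} it satisfies
\eqref{E:eta} for $\phi=p_j$. Hence
\begin{equation}\label{E:etap}
  \eta_{p_j}=D_j-\vartheta_j .
\end{equation}

Second, extend scalars to an algebraic closure of $K$, and let $e$ be a primitive
idempotent. Then $ge=g_ee$ for a scalar $g_e$. Put $h=e$ in \eqref{E:eta} and
multiply by $e$. The terms $g_e\,e\,\eta_\phi(e)$ cancel, which leaves
$e\,\eta_\phi(g)=e\,m(\phi,g,e)$. Summing over $e$ and using the symmetry of $m$,
we obtain
\begin{equation}\label{E:symmetry}
  \eta_\phi(g)=\sum_ee\,m(\phi,g,e)=\eta_g(\phi).
\end{equation}

Now put $\xi_a=\kappa_a+\eta_{\phi_a}$. It is a derivation by \eqref{E:kappa} and
\eqref{E:eta}. Since $f_i\in K$, we have $\eta_{\phi_a}(f_i)=0$. Finally,
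\eqref{E:symmetry}, \eqref{E:etap} and $\vartheta_j(\phi_a)=0$ give
$\eta_{\phi_a}(p_j)=\eta_{p_j}(\phi_a)=D_j(\phi_a)$.
\end{proof}

\section{Regularity theorem}
\label{s:regular}

\subsection{The statement}
An algebra that is finite and free over a domain of characteristic zero is
\emph{generically semisimple} if it becomes a product of fields over the fraction
field. Equivalently, the discriminant of its trace form is nonzero.

\begin{thm}[Regularity Theorem]\label{T:main}
Let $X=G/P$ be any flag variety. For all $c\in\C^I$ and all
$y\in(\C^\times)^{I'}$, the ring $\BQH_{c,y}(X)$ is regular, and it is generically
semisimple over $\C[[\tau]]$. In particular, the big quantum cohomology of $X$ is
generically semisimple.
\end{thm}

\subsection{Outline of the proof}
Regularity can be tested modulo $(\tau)^2$. There the isomorphism $\Psi$ presents
the ring by $|I|$ relations. Up to signs, their Jacobian is the $|I|\times(|I|+N)$
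matrix
\begin{equation}\label{E:Jac}
  \mathcal J=\Bigl(\ \frac{\partial f_i}{\partial x_k}\ \Bigm|\ \kappa_a(f_i)\ \Bigr),
\end{equation}
with entries in $R$ and rows indexed by $i\in I$. The second block involves
four-point invariants, which we do not know individually. We take the combination
of its columns prescribed by a unit $s_\mu$. Equation \eqref{E:unit} cancels the
poles of the corresponding vector field, and this shows that the gradients of the
$f_i$ lie in the column span of $\mathcal J$. Solomon's theorem then forces
$\mathcal J$ to have full rank.

\subsection{Main argument}

\begin{prop}\label{P:span}
For every $\mu\in\Qv$, the column vector $(\partial_\mu f_i)_{i\in I}$ is an
$R_T$-linear combination of the columns of $\mathcal J$.
\end{prop}

\begin{proof}
Let $s=s_\mu$ be the unit of Proposition~\ref{P:unit}. Write
$s=\sum_ab_a\phi_a$ with $b_a\in S[q^{\pm1}]$. Consider the
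$\C[q^{\pm1}]$-linear derivation
\[
  \xi=\sum_ab_a\,\xi_a+s\,D_\mu\colon\ R\longrightarrow F_T .
\]
By Lemma~\ref{L:xi},
\begin{equation}\label{E:xif}
  \xi(f_i)=\sum_ab_a\,\kappa_a(f_i)+s\,\partial_\mu f_i\ \in R_T .
\end{equation}
The Leibniz rule gives
$\sum_ab_aD_j(\phi_a)=D_j(s)-\sum_a\vartheta_j(b_a)\phi_a$. Hence
\[
  \xi(p_j)=\sum_ab_a\,\kappa_a(p_j)-\sum_a\vartheta_j(b_a)\,\phi_a
  +\bigl(D_j(s)+s\,D_\mu(p_j)\bigr).
\]
The last bracket vanishes by \eqref{E:unit}, so $\xi(p_j)\in R_T$. By
Lemma~\ref{L:poles}, each $\xi(x_k)$ lies in $R_T$. Comparing \eqref{E:xif} with
the chain rule, we get
\[
  s\,\partial_\mu f_i=\sum_{k\in I}\xi(x_k)\,\frac{\partial f_i}{\partial x_k}
  -\sum_ab_a\,\kappa_a(f_i)\qquad\text{for all $i\in I$.}
\]
It remains to divide by the unit $s$.
\end{proof}

\begin{cor}\label{C:rank}
The matrix $\mathcal J$ has rank $|I|$ modulo every maximal ideal $\fm$ of $R$.
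\end{cor}

\begin{proof}
We have $R/\fm=\C$. So $\fc=\fm\cap S^W$ is a maximal ideal of $S^W$, and
\[
  R_T/\fm R_T=(R/\fm)\otimes_{S^W}S=S/\fc S .
\]
Suppose that a row vector $(u_i)\in\C^I$ annihilates $\mathcal J$ modulo $\fm$.
Put $f=\sum_iu_if_i$. By Proposition~\ref{P:span}, $\partial_\mu f\in\fc S$ for
every $\mu\in\Qv$. Since $\Qv$ spans $\ft$, this says that
$df\in\fc\,\Omega^1_S$. Averaging over $W$ and using \eqref{E:Solomon}, we find
\[
  \sum_iu_i\,df_i\ \in\ \fc\,(\Omega_S^1)^W=\bigoplus_i\fc\,df_i .
\]
Thus each constant $u_i$ lies in $\fc$, and so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{T:main}}]
Let $A=\BQH_{c,y}(X)$, and let $\fn$ be a maximal ideal of $A$. Since $A$ is
finite and free over the local ring $\C[[\tau]]$, the ideal $\fn$ contains
$(\tau)$, and $\dim A_\fn=N$. Let $\fm$ be the preimage of $\fn$ under the
surjection $R\to A/(\tau)$.

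The ring $A/(\tau)^2$ is the quotient of $R_1$ by the elements $f_i-c_i$ and
$q_j-y_j$. Transporting these through \eqref{E:Psi} gives
\[
  A/(\tau)^2\ \cong\ \cO_1[x]\Big/
  \Bigl(f_i-c_i-\sum_a\tau_a\,\kappa_a(f_i)\ \Bigm|\ i\in I\Bigr),
\]
where $f_i$ and $\kappa_a(f_i)$ are regarded as polynomials in $x$ at $q=y$. Since
$(\tau)^2\subset\fn^2$, the cotangent space of $A$ at $\fn$ can be read from this
presentation. By Corollary~\ref{C:rank},
\[
  \dim_\C\fn/\fn^2=|I|+N-\operatorname{rank}(\mathcal J\bmod\fm)=N .
\]
Hence $A_\fn$ is regular, for every $\fn$.

In particular $A$ is reduced. So is its localization
$A\otimes_{\C[[\tau]]}\operatorname{Frac}\C[[\tau]]$. A reduced finite-dimensional
algebra over a field is a product of fields.
\end{proof}

\begin{remark}
The hypothesis $y_j\neq0$ enters through the units $s_\mu$, which involve negative
powers of the $q_j$. It cannot be dropped, since at $c=0$ and $q=0$ the product
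\eqref{E:big} is the cup product.
\end{remark}

\section{Unfoldings and further consequences}
\label{s:consequences}

From now on $c=0$, all classes are nonequivariant, and $y\in(\C^\times)^{I'}$ is
fixed.

\subsection{Convergence}
To apply results on analytic Frobenius manifolds we need the following estimate.
We include a proof for completeness.

\begin{lem}\label{L:converge}
At $q=y$, the series \eqref{E:big} converges for $\tau$ near $0\in H^*(X)$.
\end{lem}

\begin{proof}
Consider a nonzero invariant
$\langle\sigma_{w_1},\dots,\sigma_{w_n}\rangle_d$ with $n\ge3$ and $d\ne0$. Put
$\ell_i=\ell(w_i)$ and $e=\int_dc_1(X)$. Then all $\ell_i\ge1$, and
$\sum_i\ell_i=\dim X+e+n-3$. So $e\le n\dim X$. For a given $n$, the number of
possible degrees $d$ and the numbers $|y^d|$ are therefore at most exponential in
$n$. It suffices to bound the invariant by $C^nn!$, with $C$ depending only on
$X$.

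Embed $X$ anticanonically in $\PP^b$. Choose $k$ such that $X$ and all its Schubert
varieties are cut out, as schemes, by forms of degree $k$. Let $Y_i$ be a general
translate of the Schubert variety of class $\sigma_{w_i}$. By
\cite[Lemma 14]{FP}, the invariant counts the tuples $(\varphi,z_4,\dots,z_n)$ in
which $\varphi\colon\PP^1\to X$ has degree $d$, the points $z_i$ are distinct,
$(z_1,z_2,z_3)=(0,1,\infty)$, and $\varphi(z_i)\in Y_i$. By Kleiman's theorem,
each $\varphi(z_i)$ is a smooth point of $Y_i$.

Regard $\varphi$ as a point of $\PP^{L-1}$, where $L=(b+1)(e+1)$. The maps of
degree $d$ to $X$ form an open subset, of pure dimension $\dim X+e$, of a closed
set defined by forms of degree $k$. At most $L$ such forms are needed. So the
closure $Z$ of this open subset has degree at most $k^L$
\cite[Example 12.3.1]{Fu}.

For each $i$ choose $\ell_i$ general forms of degree $k$ vanishing on $Y_i$. They
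define $Y_i$ in $X$ near the finitely many points $\varphi(z_i)$ that occur.
Evaluating these forms at $\varphi(z_i)$ gives $\sum_i\ell_i$ divisors in
$\PP^{L-1}\times(\PP^1)^{n-3}$. They have degree $k$ in $\varphi$ and, for $i>3$,
degree $ke$ in $z_i$. The counted tuples are isolated points of the intersection
of these divisors with $Z\times(\PP^1)^{n-3}$. By \cite[\S12.2]{Fu}, their number
is at most the intersection number
\[
  \deg Z\cdot k^{\sum_i\ell_i}\prod_{i>3}(\ell_i\,e).
\]
Since $e\le n\dim X$, this is at most $C_1^nn^n\le C^nn!$ for suitable constants
$C_1$ and $C$.
\end{proof}

\subsection{The $F$-manifold of a flag variety}
By Lemma~\ref{L:converge}, a small ball $M\subset H^*(X)$ about $0$ is a Frobenius
manifold. Its Euler field is $E=c_1(X)+\sum_a(1-\deg\phi_a)\tau_a\phi_a$.
Forgetting the metric leaves an $F$-manifold in the sense of~\cite{He}. Let
$\Sigma\subset T^*M$ be the analytic spectrum of the algebra of vector fields. It
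is finite and flat over $M$. Its points over $0$ are the maximal ideals of
$\QH_y(X)$, and they correspond to the local factors of this algebra.

We use two theorems of Hertling. A germ of an $F$-manifold is a product of germs,
one for each local factor of its tangent algebra \cite[Theorem 2.11]{He}. A
generically semisimple germ with local tangent algebra and smooth analytic
spectrum is the base of a semiuniversal unfolding of an isolated hypersurface
singularity \cite[Theorem 5.6]{He}.

\begin{thm}\label{T:F}
For $M$ small enough the following hold.
\begin{enumerate}
\item The space $\Sigma$ is smooth, and $E\star_\tau$ has $N$ distinct eigenvalues
on a dense open subset of $M$.
\item Each local factor of $\QH_y(X)$ is the Milnor algebra of an isolated
hypersurface singularity of corank at most $|I|$. The germ $(M,0)$ is isomorphic,
as an $F$-manifold, to the product of the bases of the semiuniversal unfoldings of
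these singularities.
\item Let $V\subset H^*(X)$ be a linear subspace. The restriction of $\Sigma$ to
$V\cap M$ is smooth at a point over $0$ if and only if the image of $V$ generates
the corresponding local factor of $\QH_y(X)$ as a unital algebra.
\end{enumerate}
In particular, if $V$ is a graded subspace that generates the ring $H^*(X)$, then
$\star_\tau$ is semisimple for general $\tau\in V\cap M$.
\end{thm}

\begin{proof}
(1) The completed local rings of $\Sigma$ over $0$ are the local factors of
$\BQH_{0,y}(X)$. They are regular by Theorem~\ref{T:main}. Since $\Sigma\to M$ is
proper, $\Sigma$ is smooth after shrinking $M$. By the same theorem the semisimple
points are dense in $M$. Near such a point the eigenvalues of $E\star_\tau$ form a
system of local coordinates, the canonical coordinates \cite[Lecture 3]{Du1}. So
they are generically distinct.

(2) This follows from (1) and the two theorems of Hertling. The corank of a
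singularity is the embedding dimension of its Milnor algebra. It is at most $|I|$,
because the $x_k$ generate $\QH_y(X)$.

(3) Let $\fn$ be a maximal ideal of $\QH_y(X)$, and let $k=\dim\fn/\fn^2$. The
tangent map $T_\fn\Sigma\to T_0M=\QH_y(X)$ has kernel $(\fn/\fn^2)^*$. As
$\dim T_\fn\Sigma=N$, its image $U$ has codimension $k$.

Regard the $\phi_a$ as functions on $\Sigma$. Over the semisimple locus, the form
$\sum_a\phi_a\,d\tau_a$ is on each sheet the differential of a canonical
coordinate. Hence $\sum_ad\phi_a\wedge d\tau_a$ vanishes on a dense open subset of
the manifold $\Sigma$, and so everywhere. Evaluate it on a vector
$\nu\in(\fn/\fn^2)^*$ and a vector with image $u\in U$. The result is $\nu(u)=0$,
where $\nu$ is viewed as a derivation of $\QH_y(X)$ at $\fn$. Thus
$U\subset\C+\fn^2$. Both spaces have codimension $k$, so $U=\C+\fn^2$.

The restriction of $\Sigma$ to $V\cap M$ has dimension $\dim V$ at $\fn$. Its
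tangent space there has dimension
\[
  k+\dim(V\cap U)=\dim V+N-\dim(V+U).
\]
So it is smooth at $\fn$ exactly when $V+\C+\fn^2=\QH_y(X)$. This is the condition
that $V$ generate the local factor at $\fn$.

Finally, a graded subspace that generates $H^*(X)$ also generates $\QH_y(X)$, by
induction on degree. The restriction of $\Sigma$ is then smooth, hence reduced,
near the fiber over $0$. So its general fiber is reduced.
\end{proof}

\subsection{Virasoro constraints and quantum $K$-theory}
Givental~\cite{G3} attached a descendant potential to every semisimple conformal
Frobenius manifold, and proved that it satisfies the Virasoro constraints.
Teleman~\cite{T1} proved that, for a smooth projective variety with generically
semisimple quantum cohomology, this potential is the Gromov--Witten potential. By
Theorem~\ref{T:main} and Lemma~\ref{L:converge}, their results apply to $X$.

\begin{cor}\label{C:Vir}
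For every flag variety $G/P$, the total descendant potential is given by
Givental's formula, and the Virasoro constraints hold in all genera.
\end{cor}

We end with the big quantum $K$-ring of Givental and Lee~\cite{G2,Lee}. Let
$\cO^w\in K(X)$ be the class of the structure sheaf of the opposite Schubert
variety, and now put $\tau=\sum_w\tau_w\cO^w$. Define
\[
  \mathcal G_{uvw}=\sum_{d,n}\frac{q^d}{n!}\,
  \langle\cO^u,\cO^v,\cO^w,\tau,\dots,\tau\rangle^K_d\ \in\ \C[[q,\tau]],
\]
where the bracket is the Euler characteristic, on $\overline M_{0,n+3}(X,d)$, of
the product of the pullbacks of its arguments. The structure constants $C_{uv}^z$
of the ring are determined by
$\sum_zC_{uv}^z\,\mathcal G_{zw1}=\mathcal G_{uvw}$, where $1$ is the identity of
$W$.

\begin{cor}\label{C:QK}
The big quantum $K$-ring of $G/P$ is generically semisimple over $\C[[q,\tau]]$.
\end{cor}

\begin{proof}
The Chern character of $\cO^w$ is $\sigma_w$ plus terms of higher degree. Apply
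the Riemann--Roch theorem \cite[Chapter 18]{Fu} to the coarse moduli space, whose
general point has no automorphisms. It shows that a $K$-theoretic invariant of
Schubert classes vanishes when the sum of the lengths exceeds
$\dim\overline M_{0,n+3}(X,d)=\dim X+\deg q^d+n$. When the two numbers are equal,
it is the cohomological invariant.

Substitute $q^d\mapsto\varepsilon^{\deg q^d}q^d$ and
$\tau_z\mapsto\varepsilon^{1-\ell(z)}\tau_z$ in $\mathcal G_{uvw}$, and multiply
by $\varepsilon^{\dim X-\ell(u)-\ell(v)-\ell(w)}$. By the previous paragraph, the
result $\widetilde{\mathcal G}_{uvw}$ lies in $\C[\varepsilon][[q,\tau]]$. At
$\varepsilon=0$ it is the corresponding series for big quantum cohomology.

The discriminant of the trace form, times a suitable power of
$\det(\mathcal G_{uv1})$, is a universal polynomial $\Pi$ in the
$\mathcal G_{uvw}$. Rescaling the basis and the metric by powers of $\varepsilon$
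multiplies it by a power of $\varepsilon$. So $\Pi(\mathcal G)=0$ would imply
$\Pi(\widetilde{\mathcal G})=0$. At $\varepsilon=0$ this contradicts
Theorem~\ref{T:main}.
\end{proof}

\end{document}
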